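\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
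\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}

\title[Full subfactors and von Neumann's problem]{Full subfactors, equivalence relations\\ and von Neumann's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonamenable type $\II_1$ factor in which every type $\II_1$ subfactor has property Gamma. In particular, it does not contain the free group factor $L(\F_2)$, which answers von Neumann's problem for factors in the negative. The factor comes from an ergodic probability measure preserving equivalence relation. This relation is nonamenable and does not contain the orbits of any free action of $\F_2$, so the measurable version of von Neumann's problem has a negative answer too. We also obtain, for every $\lambda\in[0,1]$, a nonamenable type $\III_\lambda$ factor with no full type $\II_1$ subfactor with expectation.
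\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}
Factors with separable predual have many amenable subfactors. Popa \cite{Po81} found an irreducible copy of the hyperfinite factor $R$ in every type $\II_1$ factor. Marrakchi \cite[Theorem D]{Ma18} found irreducible amenable subfactors with expectation in every type $\III_1$ factor, and the solution of Connes' bicentralizer problem by Houdayer and Marrakchi \cite{HM26} allows one to take them of type $\II_1$. This paper is about the opposite question. Does a nonamenable factor always have a subfactor which is nonamenable for one of the two classical reasons, freeness or spectral gap? We show that it need not.

\subsection*{Full subfactors}
A type $\II_1$ factor $P$ is \emph{full} if it does not have property Gamma. The basic example is $L(\F_2)$ \cite{MvN43}. Connes \cite{Co76} proved that $P$ is full exactly when the conjugation action of its unitary group on $\rL^2(P)$ has spectral gap, or equivalently when the $C^*$-algebra $C^*_{\lambda\cdot\rho}(P)$ generated by the left and right multiplications contains the compact operators. Marrakchi \cite[Theorem A]{Ma18} extended this last criterion to factors of all types. It shows that a type $\II_1$ factor with a full $\II_1$ subfactor cannot be amenable, and one may ask for a converse.

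\begin{question}
Does every nonamenable type $\II_1$ factor contain $L(\F_2)$? Does it at least contain some full type $\II_1$ factor?
\end{question}

The first part is known as von Neumann's problem for $\II_1$ factors. The original problem, for groups, was solved negatively by Olshanskii \cite{Ol80}. This does not settle the question, because a group factor has many more subalgebras than the group has subgroups. Indeed, Gaboriau and Lyons \cite{GL09} proved that $\rL^\infty([0,1]^G)\rtimes G$ contains $L(\F_2)$ for every countable nonamenable group $G$. To our knowledge, both parts of the question were open.

\begin{letterthm}\label{main factor}
There exists a nonamenable type $\II_1$ factor $M$ with separable predual such that no type $\II_1$ subfactor of $M$ is full. In particular, $M$ does not contain $L(\F_2)$. Moreover, $M$ has a Cartan subalgebra and $M\cong M\ovt R$.
\end{letterthm}

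Since $M\cong M\ovt R$, all corners and finite amplifications of $M$ are isomorphic to $M$, so non-unital embeddings are excluded as well. A type $\III$ factor contains $\B(\ell^2)$, so in that setting one has to consider subfactors with a faithful normal conditional expectation.

\begin{lettercor}\label{cor types}
Let $M$ be the factor of Theorem \ref{main factor} and let $Q$ be an amenable factor with separable predual. Then $M\ovt Q$ has no full type $\II_1$ subfactor with expectation. In particular, for every $\lambda\in[0,1]$, there is a nonamenable type $\III_\lambda$ factor which does not contain $L(\F_2)$ with expectation.
\end{lettercor}

\subsection*{Equivalence relations}
All equivalence relations below have countable classes and are probability measure preserving (p.m.p.). The theorem of Gaboriau and Lyons says, more precisely, that the orbit relation of $G\curvearrowright[0,1]^G$ contains the orbits of a free action of $\F_2$. Bowen \cite{Bo19} extended this to all nontrivial Bernoulli shifts, and Bowen, Hoff and Ioana \cite{BHI18} to the Bernoulli extension with diffuse base of any ergodic nonamenable relation. These results use independent random labels on the orbits. They leave open the following question, see \cite{KM04,GL09}.

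\begin{question}
Does every ergodic nonamenable p.m.p.\ equivalence relation contain the orbits of an essentially free action of $\F_2$?
\end{question}

\begin{letterthm}\label{main relation}
For every $\varepsilon\in\,]0,1[$, there is an ergodic p.m.p.\ equivalence relation $\cR$ on a standard probability space $(\Omega,\mu)$ with the following properties.
\begin{itemize}
\item[$(\rm i)$] $\cR$ contains the orbits of an action of $\F_2$ in whose Schreier graphs every set of $s$ vertices spans at most $(1+\varepsilon)s$ edges. In particular, $\cR$ is not amenable.
\item[$(\rm ii)$] If $Y\subset\Omega$ has positive measure, then $\cR|_Y$ does not contain the orbits of any essentially free action of $\F_2$ on $Y$.
\end{itemize}
\end{letterthm}

Thus the answer is negative even when the orbit graphs are, isoperimetrically, as close to the $4$-regular tree as we like. The factor of Theorem \ref{main factor} is $L(\cR)$.

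\begin{lettercor}\label{cor cost}
Every ergodic subrelation of $\cR$ has cost $1$, and every ergodic treeable subrelation of $\cR$ is hyperfinite.
\end{lettercor}

The action in $(\rm i)$ is not free. Our results do not decide whether $L(G)$ contains $L(\F_2)$ for every nonamenable group $G$, nor whether every free p.m.p.\ action of $G$ satisfies the conclusion of the Gaboriau--Lyons theorem.

\subsection*{The construction}
Let a free group act on a large random finite set $X$, and color the edges of the Schreier graph with many colors. Attach a new generator to each edge, in such a way that generators of the same color are free and generators of different colors commute. The old generators become matrices over the new group $\Lambda$, which is a direct product of free groups. We repeat this operation on each free factor of $\Lambda$, and so on. The factor $M$ is the limit.

Two estimates pull in opposite directions. First, the operation creates no dense finite subgraph, so nonamenability survives in the limit (Section \ref{section sparse}). Second, two paths of length $O(\log|X|)$ rarely carry distinct edges of the same color, so two long words can be exchanged at a small cost (Section \ref{section exchange}). The cost is exponential in the length, with a \emph{universal} rate. This is incompatible with a sufficiently large spectral gap (Section \ref{section full}).

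Several ingredients come from elsewhere. The passage to $\Lambda$ is a partially commutative version of the Magnus embedding \cite{Mag39}, and its iteration is a wreath recursion as in \cite{Ne05}. The example of $q$-Gaussian algebras with infinitely many generators \cite{Ca23} suggested that norm estimates of free type can coexist with a rigid form of approximate commutation. Playing commutation against spectral gap goes back to Popa, see \cite{Po07}. The estimates on random graphs are of a standard kind, see for instance \cite{Fr08}, and our main error bound uses the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV24}.

\tableofcontents

\section{Notations and preliminaries}

\subsection*{Basic notations}
For a type $\II_1$ factor, $\tau$ is the trace, $\|x\|_2=\tau(x^*x)^{1/2}$, and $\lambda,\rho$ are the left and right multiplications on its $\rL^2$-space. We write $\M_D$ for the algebra of $D\times D$ matrices and $\M_X$ for the algebra of matrices indexed by a finite set $X$. Matrix units are denoted by $e_{p,q}$. If $\Gamma$ is a group, $\M_D\otimes\C[\Gamma]$ carries its canonical tracial state, the associated norm $\|\cdot\|_2$, and the norm $\|\cdot\|_{\max}$ of $\M_D\otimes C^*(\Gamma)$, where $C^*(\Gamma)$ is the full group $C^*$-algebra.

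Let $v_1,\dots,v_N$ be elements of a $*$-algebra. For $a\in\{1,\dots,N\}^\ell$, we put $v_a=v_{a_1}\cdots v_{a_\ell}$, and $\E_a$ denotes the uniform average over all such $a$. The family is \emph{symmetric} if $N$ is even and $v_{i+N/2}=v_i^*$ for $i\leq N/2$.

\subsection*{Graphs}
A graph $Y$ has a vertex set $V(Y)$ and an edge set $E(Y)$. Loops and multiple edges are allowed. A path is \emph{reduced} if it never backtracks, and the \emph{girth} is the length of a shortest cycle. An \emph{immersion} is a morphism of graphs which is injective on the half-edges at each vertex. We call $Y$ \emph{$\theta$-sparse} if $|E(Z)|\leq\theta|V(Z)|$ for every finite subgraph $Z$.

Let $\F(S)$ be the free group on a finite set $S$. We identify an $\F(S)$-set $X$ with its Schreier graph, which has one edge $[s,x]$ from $x$ to $sx$ for each $(s,x)\in S\times X$. Its girth is larger than $K$ exactly when no nontrivial element of length at most $K$ has a fixed point.

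\begin{lem}\label{lem graphs}
Let $Y$ be a $\theta$-sparse graph, with $\theta\geq1$.
\begin{itemize}
\item[$(\rm i)$] Every graph which admits an immersion into $Y$ is $\theta$-sparse.
\item[$(\rm ii)$] Suppose that $Y$ has girth larger than an integer $K\geq1$, and put $\theta'=\theta(1+1/K)$. For every finitely supported weight $E(Y)\to\N$, some forest in $Y$ carries at least a proportion $1/\theta'$ of the total weight.
\end{itemize}
\end{lem}

\begin{proof}
$(\rm i)$. Let $Z\to Y$ be an immersion with $Z$ finite, and let $n(y)$ be the number of vertices above $y$. There are at most $\min(n(y),n(y'))$ edges above an edge with endpoints $y,y'$. If $Y_j$ is the subgraph induced on $\{y\mid n(y)\geq j\}$, then
$$|E(Z)|\leq\sum_{j\geq1}|E(Y_j)|\leq\theta\sum_{j\geq1}|V(Y_j)|=\theta|V(Z)|.$$

$(\rm ii)$. A finite connected subgraph $Z$ is either a tree or has at least $K+1$ vertices. In both cases $|E(Z)|\leq\theta'(|V(Z)|-1)$. Hence a maximal forest in a finite subgraph contains at least a proportion $1/\theta'$ of its edges. Let $E_j$ be the set of edges of weight at least $j$. By adding edges in decreasing order of weight, we obtain a forest $T$ such that $T\cap E_j$ is a maximal forest in $E_j$ for every $j\geq1$. Now sum the inequalities $|T\cap E_j|\geq|E_j|/\theta'$.
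\end{proof}

\subsection*{Colored actions}
By a \emph{product of free groups} we mean a group
$$\Gamma=\F(S_1)\times\dots\times\F(S_m),$$
where $m\geq1$ and the sets $S_\beta$ are finite and nonempty. The elements of the $S_\beta$ are called the \emph{generators}, and $|g|$ is the corresponding word length.

A \emph{colored action} of $\Gamma$ consists of an integer $t\geq1$ and, for each $\beta$, a nonempty finite $\F(S_\beta)$-set $X_\beta$ with a map $c_\beta:E(X_\beta)\to\{1,\dots,t\}$. The \emph{color} of an edge $e\in E(X_\beta)$ is
$$(\beta,c_\beta(e))\in\cC=\{1,\dots,m\}\times\{1,\dots,t\}.$$
For $j\in\cC$, let $\Lambda_j$ be the free group on the set of edges of color $j$. For $I\subset\cC$, put $\Lambda_I=\prod_{j\in I}\Lambda_j$, and let $\Lambda=\Lambda_\cC$. The components of $g\in\Lambda$ are denoted by $g_j$ and $g_I$. After discarding the trivial factors, $\Lambda$ is again a product of free groups.

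The group $\F(S_\beta)$ acts on $\widetilde X_\beta=X_\beta\times\Lambda_{\{\beta\}\times\{1,\dots,t\}}$ by
$$s(x,g)=(sx,[s,x]g),\qquad s\in S_\beta,$$
and $\widetilde X_\beta\to X_\beta$ is a covering of graphs. Put $X=\prod_\beta X_\beta$. The product action of $\Gamma$ on $\prod_\beta\widetilde X_\beta=X\times\Lambda$ has the form
$$g(x,h)=(gx,g|_x\,h).$$
The \emph{section} $g|_x\in\Lambda$ is obtained by multiplying the edges along $m$ reduced paths, one in each $X_\beta$, of total length $|g|$. In particular, its length is at most $|g|$, and every section of a generator is a generator. Since $(gh)|_x=g|_{hx}\,h|_x$, the formula
$$\pi(T\otimes g)=\sum_{x\in X}T\otimes e_{gx,x}\otimes g|_x$$
defines a unital $*$-homomorphism
$$\pi:\M_D\otimes\C[\Gamma]\to\M_D\otimes\M_X\otimes\C[\Lambda].$$
It is contractive for the maximal norms.

\section{Sparse covers}\label{section sparse}

In this section we consider a single free group $\F(S)$, and $K\geq10$ is an integer. The first lemma provides the finite actions that we will use.

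\begin{lem}\label{lem random}
There is an integer $q$ such that, for every large enough $n$, there is an $\F(S)$-set $X$ with $qn$ points and the following properties, where $r=\lfloor\sqrt{\log n}\rfloor$.
\begin{itemize}
\item[$(\rm i)$] The girth of $X$ is larger than $K$.
\item[$(\rm ii)$] Every subgraph with at most $n/\log n$ vertices is $(1+\frac1{2K})$-sparse.
\item[$(\rm iii)$] There are at most $4r+1$ reduced paths of length at most $r$ from any given vertex to any given vertex.
\end{itemize}
\end{lem}

\begin{proof}
Let the generators act on $X'=\{1,\dots,n\}$ by independent uniform random permutations. A random permutation maps $i$ given points into a given set of size $s$ with probability at most $(s/n)^i$. So the probability that some set of $s$ vertices spans at least $s+i$ edges is at most
$$\binom ns2^{|S|s}(s/n)^{s+i}\leq C^s(s/n)^i,\qquad C=3\cdot2^{|S|}.$$
Use this with $i=1$ for $s\leq3r+1$. These terms have sum $n^{-1+o(1)}$. Use it with $i=\lceil s/2K\rceil$ for $3r+1<s\leq n/\log n$. For large $n$ these terms are at most $2^{-s}$, so their sum also tends to $0$. We can therefore choose the permutations so that $X'$ satisfies $(\rm ii)$ and no subgraph with at most $3r+1$ vertices has more edges than vertices.

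Let $A$ be the set of elements of $\F(S)$ of length at most $r$ which send $x\in X'$ to $y\in X'$, and suppose that $g_0\in A$. For $g,g'\in A$, the union of the three paths from $x$ given by $g_0,g,g'$ is connected and has at most $3r+1$ vertices. Hence its fundamental group is cyclic, and $g_0^{-1}g$ commutes with $g_0^{-1}g'$. So $g_0^{-1}A$ lies in a cyclic subgroup of $\F(S)$. Such a subgroup has at most $4r+1$ elements of length at most $2r$. This proves $(\rm iii)$ for $X'$.

Finally, let $H$ be a finite quotient of $\F(S)$, independent of $n$, in which every nontrivial element of length at most $K$ survives. Then $X=X'\times H$ satisfies $(\rm i)$. It covers $X'$, so it inherits $(\rm iii)$, and it inherits $(\rm ii)$ by Lemma \ref{lem graphs}.$(\rm i)$.
\end{proof}

The next lemma says that if the small subgraphs of $X$ are sparse, then \emph{all} finite subgraphs of $\widetilde X$ are sparse, whatever the coloring.

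\begin{lem}\label{lem cover}
Let $X$ be a finite $\F(S)$-set whose edges are colored with $t$ colors. Suppose that $X$ has girth larger than $K$ and that every subgraph with at most $9K^2t$ vertices is $(1+\frac1{2K})$-sparse. Then $\widetilde X$ is $\theta$-sparse, where
$$\theta=\Big(1+\frac1{2K}\Big)\Big(1-\frac2K\Big)^{-1}.$$
Consequently, for every finitely supported weight $E(\widetilde X)\to\N$, some forest in $\widetilde X$ carries at least a proportion $(1+5/K)^{-1}$ of the total weight.
\end{lem}

\begin{proof}
For a vertex $z=(x,g)$ of $\widetilde X$, put $h_j(z)=|g_j|$ and $h(z)=\sum_jh_j(z)$. Crossing an edge which lies above an edge $e$ of color $j$ multiplies $g_j$ on the left by $e^{\pm1}$. This either adds a first letter to the reduced word $g_j$ or cancels its first letter. So $h_j$ and $h$ change by the same amount $\pm1$, and the other $h_i$ do not change.

\emph{Step 1: bounding the heights.} Let $Z$ be a finite subgraph of $\widetilde X$, and let $p,p'$ be residues modulo $K$. Delete an edge of color $j$ if the maximum of $h_j$ on its endpoints is congruent to $p$, or if the maximum of $h$ on its endpoints is congruent to $p'$. By averaging, we can choose $p,p'$ so that at most a proportion $2/K$ of the edges is deleted. On each connected component $Z'$ of what remains, each of the functions $h_j$ and $h$ varies by at most $K-1$. It is enough to prove that
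\begin{equation}\label{eq component}
|E(Z')|\leq\Big(1+\frac1{2K}\Big)|V(Z')|.
\end{equation}
This is clear if $Z'$ is a tree. Otherwise, by removing leaves repeatedly, we may assume that every vertex of $Z'$ has degree at least $2$.

\emph{Step 2: a small subgraph of $X$.} Fix a vertex $z_0=(x_0,g)$ of $Z'$. Let $Y_0\subset X$ be the subgraph formed by $x_0$ and by all edges which occur among the first $K$ letters of one of the words $g_j$. It has at most $n_0=3Kt$ vertices. We enlarge it to a subgraph $Y$ with the following property:
\begin{itemize}
\item[$(*)$] a reduced path of length at most $K$ which starts at a vertex of $Y$, and whose first edge is not in $Y$, never returns to a vertex of $Y$.
\end{itemize}
As long as some path violates $(*)$, stop it at its first return and add it to the subgraph. By the girth assumption, this adds $l$ edges and $l-1$ vertices for some $l\leq K$. After $3n_0$ such additions, we would have a subgraph with
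$$|V|\leq3n_0K=9K^2t\qquad\text{and}\qquad|E|-|V|\geq2n_0>\frac{|V|}{2K},$$
which is excluded. So the process stops earlier. The resulting graph $Y$ satisfies $(*)$ and has at most $9K^2t$ vertices, hence it is $(1+\frac1{2K})$-sparse.

\emph{Step 3: $Z'$ lies above $Y$.} Let $z=(x,g')$ be a vertex which can be reached from $z_0$ by a path in $Z'$ lying above $Y$. Along this path, every letter that is added is an edge of $Y$ or its inverse, and at most $K-1$ letters of the original word $g_j$ are cancelled, by the bound on the variation of $h_j$. So the first letter of each nonempty word $g'_j$ is an edge of $Y$ or its inverse.

Suppose that some edge of $Z'$ at $z$ does not lie above $Y$. Since all degrees are at least $2$, it is the first edge of a reduced path of length $K$ in $Z'$. The projection of this path to $X$ is reduced. Its $K$ edges are outside $Y$ by $(*)$, and they are distinct by the girth assumption. Hence none of the $K$ steps cancels a letter, and $h$ increases by $K$ along the path. This contradicts Step 1.

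Since $Z'$ is connected, it follows that $Z'$ lies above $Y$. The projection $Z'\to Y$ is an immersion, so Lemma \ref{lem graphs}.$(\rm i)$ gives \eqref{eq component}.

The last assertion follows from Lemma \ref{lem graphs}.$(\rm ii)$, because $\widetilde X$ has girth larger than $K$ and $\theta(1+1/K)\leq1+5/K$ for $K\geq10$.
\end{proof}

\section{Exchanging long words}\label{section exchange}

The main theorem of this section moves a word $v_b$ from the right of a word $v_a$ to its left. It is essential that the constants $16$ and $4$ in the statement do not depend on any of the data.

\begin{thm}\label{thm exchange}
Let $\Gamma=\F(S_1)\times\dots\times\F(S_m)$ be a product of free groups, let $K\geq10$, and let $v_1,\dots,v_N\in\M_D\otimes\C[\Gamma]$ satisfy $\|v_i\|_{\max}\leq1$. Then there exist a colored action of $\Gamma$, an integer $\ell\geq1$, and elements
$$y_\kappa,\ w_{b,\kappa}\in\M_D\otimes\M_X\otimes\C[\Lambda],\qquad1\leq\kappa\leq2^{16\ell},\quad b\in\{1,\dots,N\}^\ell,$$
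of maximal norm at most $1$, such that:
\begin{itemize}
\item[$(\rm i)$] each $X_\beta$ satisfies the assumptions of Lemma \ref{lem cover};
\item[$(\rm ii)$] averaging over $a,b\in\{1,\dots,N\}^\ell$, we have
$$\E_{a,b}\Big\|\pi(v_av_b)-\sum_\kappa w_{b,\kappa}\,\pi(v_a)\,y_\kappa\Big\|_2^2\leq4^{-\ell}.$$
\end{itemize}
\end{thm}

We first describe the approximation for an arbitrary colored action. Let $g\mapsto\check g$ be the anti-automorphism of $\Lambda$ which fixes each generator. It extends to a $*$-anti-automorphism of $\C[\Lambda]$, which preserves $\|\cdot\|_{\max}$. Put $\mathcal B=\M_D\otimes\M_X\otimes\C[\Lambda]$. For $I\subset\cC$, $T\in\M_D\otimes\M_X$ and $g\in\Lambda$, define an operator on $\rL^2(\mathcal B)$ by
\begin{equation}\label{eq hybrid}
\rho_I(T\otimes g)\,\xi=(1\otimes\check g_{\cC\setminus I})\,\xi\,(T\otimes g_I).
\end{equation}
Then $\rho_I$ extends linearly to a unital $*$-anti-representation of $\mathcal B$, so $\|\rho_I(x)\|\leq\|x\|_{\max}$. For $I=\cC$ it is the right multiplication. Put
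$$\Delta_J=\sum_{I\subset J}(-1)^{|J\setminus I|}\rho_I,\qquad\text{so that}\qquad\rho_\cC=\sum_{J\subset\cC}\Delta_J.$$
Under the identification $\C[\Lambda]=\bigotimes_j\C[\Lambda_j]$, we have
\begin{equation}\label{eq delta}
\Delta_J(T'\otimes g')(T\otimes g)=TT'\otimes\bigotimes_{j\in J}(g_jg'_j-\check g'_jg_j)\otimes\bigotimes_{j\notin J}\check g'_jg_j.
\end{equation}
We truncate the expansion of $\rho_\cC$ at order $m$, the number of free factors of $\Gamma$. For $f,h\in\M_D\otimes\C[\Gamma]$, the resulting error is
\begin{equation}\label{eq error}
\Err(f,h)=\pi(fh)-\sum_{|J|<m}\Delta_J(\pi(h))\,\pi(f)=\sum_{|J|\geq m}\Delta_J(\pi(h))\,\pi(f).
\end{equation}
The number of pairs $I\subset J\subset\cC$ with $|J|<m$ is at most
\begin{equation}\label{eq pairs}
\sum_{i<m}(2mt)^i\leq(2mt)^m-1.
\end{equation}

We estimate the error for a random coloring. Expanding $f$ and $h$ in the group and taking absolute values would lose a factor which is exponential in their length. We avoid this loss with the following extrapolation argument from \cite{CGTV24}.

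\begin{lem}\label{lem polynomial}
Let $\chi$ be a real polynomial of degree at most $d$, where $d\geq1$. Suppose that $|\chi(1/t)|\leq B$ for all integers $t$ with $4d^2\leq t\leq16d^4$. Then $|\chi|\leq2B$ on $[0,\frac1{4d^2}]$.
\end{lem}

\begin{proof}
Put $\delta=\frac1{4d^2}$ and let $A$ be the maximum of $|\chi|$ on $[0,\delta]$. Markov's inequality for polynomials gives $|\chi'|\leq2d^2A/\delta$ on this interval. Every point of $[0,\delta]$ is within $\delta^2$ of one of the points $1/t$ in the statement. Hence $A\leq B+2d^2\delta A=B+A/2$.
\end{proof}

\begin{lem}\label{lem error}
Fix the finite $\F(S_\beta)$-sets $X_\beta$. Let $f,h\in\M_D\otimes\C[\Gamma]$ have maximal norm at most $1$ and be supported on elements of length at most $L$, where $L\geq1$. Let $t\geq64L^2$, and choose all values $c_\beta(e)$ independently and uniformly in $\{1,\dots,t\}$. Then the expectation of $\|\Err(f,h)\|_2^2$ is at most
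$$2\,(2^{13}mL^4)^{3m}\,t^{-m}.$$
\end{lem}

\begin{proof}
Let $\psi(t)$ denote this expectation, for any integer $t\geq1$. We claim that $\psi(t)=t^{-m}\chi(1/t)$ for a real polynomial $\chi$ of degree at most $4L$.

Both $\pi(f)$ and $\pi(h)$ are finite sums of terms $T\otimes\overline p$, where $p$ is a formal word of length at most $L$ in the edges of the $X_\beta$ and their inverses, and $\overline p$ is its image in $\Lambda$. The matrices $T$ and the formal words $p$ depend neither on $t$ nor on the coloring. Insert these sums in the last expression of \eqref{eq error}. This writes $\|\Err(f,h)\|_2^2$ as a finite sum of inner products, each of which involves four formal words, hence a set $U$ of at most $4L$ edges.

By \eqref{eq delta}, only sets $J$ of colors which occur in $U$ contribute to such an inner product, and its value depends on the coloring only through the partition of $U$ into color classes. Moreover, $g_jg'_j=\check g'_jg_j$ if $g_j$ and $g'_j$ are powers of a single generator. So the inner product vanishes unless at least $m$ classes contain two or more edges.

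Suppose that $U$ contains $n_\beta$ edges of $X_\beta$, and prescribe a partition of them into $k_\beta$ classes for each $\beta$. The probability that the coloring induces these partitions is
$$\prod_{\beta=1}^m\ t^{-(n_\beta-k_\beta)}\prod_{0\leq i<k_\beta}\Big(1-\frac it\Big),$$
for every $t\geq1$. This is a polynomial in $1/t$ of degree at most $4L$. For the partitions which contribute, we have $\sum_\beta(n_\beta-k_\beta)\geq m$. Since $\psi$ takes real values, the claim follows.

Each $\rho_I(\pi(h))$ is a contraction, and $\|\pi(f)\|_2\leq1$. So the first expression in \eqref{eq error}, together with \eqref{eq pairs}, gives $\|\Err(f,h)\|_2\leq(2mt)^m$ for every coloring. Therefore
$$|\chi(1/t)|\leq t^m(2mt)^{2m}\leq(2mt)^{3m}\qquad\text{for all }t\geq1.$$
Apply Lemma \ref{lem polynomial} with $d=4L$ and $B=(2m\cdot16d^4)^{3m}=(2^{13}mL^4)^{3m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm exchange}]
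Let $L_0\geq1$ be an integer which bounds the lengths of the group elements in the supports of the $v_i$. For a large integer $\nu$, put
$$n=16^\nu,\qquad\ell=m\nu,\qquad L=L_0\ell,\qquad t=\lfloor n/(\log n)^2\rfloor,\qquad r=\lfloor\sqrt{\log n}\rfloor.$$
All asymptotic notation refers to $\nu\to\infty$, with the data of the theorem fixed. We have
$$L=O(\log n),\qquad4^{-\ell}=n^{-m/2},\qquad2^{16\ell}=n^{4m}.$$
Choose each $X_\beta$ by Lemma \ref{lem random}. Since $9K^2t\leq n/\log n$ for large $n$, item $(\rm i)$ holds for every coloring.

\emph{Step 1: choice of the coloring.} Color the edges at random. By Lemma \ref{lem error}, the expectation of $\E_{a,b}\|\Err(v_a,v_b)\|_2^2$ is at most $n^{-m+o(1)}$. So, with probability tending to $1$,
\begin{equation}\label{eq good coloring}
\E_{a,b}\|\Err(v_a,v_b)\|_2^2\leq n^{-m/2}=4^{-\ell}.
\end{equation}
Put $s=\lceil(\log n)^3\rceil$. Each $X_\beta$ has $O(n)$ edges, so the probability that a given color is used at least $s$ times is at most $\binom{O(n)}st^{-s}\leq(O(1)/\log n)^s=o(1/n)$. We can thus fix a coloring which satisfies \eqref{eq good coloring} and uses each color at most $s$ times.

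\emph{Step 2: few words use a given small set of colors.} For $I\subset\cC$ with $|I|<m$, let
$$\Sigma_I=\{(g|_x)_I\mid g\in\Gamma,\ |g|\leq L,\ x\in X\}\subset\Lambda_I.$$
We claim that $|\Sigma_I|\leq n^{o(1)}$, uniformly in $I$. Call an edge \emph{marked} if its color is in $I$. There are at most $ms$ marked edges. An element of $\Sigma_I$ is determined by the sequences of oriented marked edges along $m$ reduced paths of length at most $L$. Cut each path into $\lceil L/r\rceil$ pieces of length at most $r$, some of which may be empty. If a piece contains a marked edge, its contribution is determined by its subpath which begins with the first marked edge and ends with the last one. This is a reduced path of length at most $r$ between two endpoints of marked edges. By Lemma \ref{lem random}.$(\rm iii)$, we get
$$|\Sigma_I|\leq\big(1+(2ms)^2(4r+1)\big)^{m\lceil L/r\rceil}=\exp\big(O(\sqrt{\log n}\,\log\log n)\big),$$
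which proves the claim.

\emph{Step 3: counting the terms.} Let $(e_{p,q})$ be the matrix units of $\M_D\otimes\M_X$. For $|I|<m$, write
$$\pi(v_b)=\sum_{p,q}\sum_{g\in\Sigma_I}e_{p,q}\otimes g\,z_{b,I,p,q,g},\qquad z_{b,I,p,q,g}\in\C[\Lambda_{\cC\setminus I}].$$
Each $z_{b,I,p,q,g}$ is obtained from the image of $\pi(v_b)$ in
$$\M_D\otimes\M_X\otimes C^*_r(\Lambda_I)\otimes_{\min}C^*(\Lambda_{\cC\setminus I})$$
by a slice map of norm $1$. Hence its maximal norm is at most $1$. By \eqref{eq hybrid},
$$\rho_I(\pi(v_b))\,\pi(v_a)=\sum_{p,q}\sum_{g\in\Sigma_I}(1\otimes\check z_{b,I,p,q,g})\,\pi(v_a)\,(e_{p,q}\otimes g).$$
For $\kappa=(J,I,p,q,g)$ with $I\subset J$, $|J|<m$ and $g\in\Sigma_I$, put
$$w_{b,\kappa}=(-1)^{|J\setminus I|}\,1\otimes\check z_{b,I,p,q,g},\qquad y_\kappa=e_{p,q}\otimes g.$$
With this choice, $(\rm ii)$ is exactly \eqref{eq good coloring}. By \eqref{eq pairs} and Step 2, the number of indices $\kappa$ is at most
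$$(2mt)^m\,(D|X|)^2\,n^{o(1)}\leq n^{3m+o(1)},$$
which is less than $2^{16\ell}$ for large $\nu$. We complete the list with zeros.
\end{proof}

\section{The limit equivalence relation}

Fix $\varepsilon\in\,]0,1[$. We construct inductively products of free groups $\Gamma_k$ and finite $\Gamma_k$-sets $W_k$, starting with $\Gamma_0=\F_2$. We put
$$\cA_k=\M_{W_0}\otimes\dots\otimes\M_{W_{k-1}}\otimes\C[\Gamma_k],$$
and we also construct unital $*$-homomorphisms $\pi_k:\cA_k\to\cA_{k+1}$.

A \emph{test} of level $j$ is a finite family in $\cA_j$ whose members have coefficients in $\Q+\mathrm i\Q$ and maximal norm at most $1$. We enumerate the tests of level $j$ as soon as $\cA_j$ is defined. Fix a surjection $k\mapsto(j(k),i(k))$ from $\N$ onto $\N^2$ with $j(k)\leq k$.

Suppose that $\cA_k$ has been constructed. Choose an integer $K_k\geq\max(10,k)$ such that
\begin{equation}\label{eq summable}
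1+5/K_k\leq(1+\varepsilon)^{2^{-k-1}}.
\end{equation}
If $k\geq1$, the previous step has produced finitely many \emph{error terms} $x\in\cA_k$, defined below. We also require that $K_k$ bound the lengths of all group elements in the supports of the corresponding elements $x^*x$.

Apply Theorem \ref{thm exchange} to $\Gamma_k$, to $K_k$, and to the image in $\cA_k$ of the test number $i(k)$ of level $j(k)$. We get a colored action, with its set $X$, its group $\Lambda$ and its homomorphism $\pi$. Put
$$\Gamma_{k+1}=\Lambda,\qquad W_k=X\times\{0,1\}.$$
The group $\Gamma_k$ acts trivially on $\{0,1\}$, and we let $g|_{(x,i)}=g|_x$. We view $\M_X$ as the subalgebra $\M_X\otimes1$ of $\M_{W_k}$ and we put $\pi_k=\pi$. The error terms of this step are the elements
$$\pi(v_av_b)-\sum_\kappa w_{b,\kappa}\,\pi(v_a)\,y_\kappa\in\cA_{k+1}$$
from Theorem \ref{thm exchange}.$(\rm ii)$. This completes the induction.

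Let $\Omega_k=\prod_{j\geq k}W_j$, with the product of the uniform measures. The recursion
$$g(\omega_k,\omega_{k+1},\dots)=\big(g\omega_k,\ g|_{\omega_k}(\omega_{k+1},\dots)\big)$$
defines an action of $\Gamma_k$ on $\Omega_k$. It permutes the cylinders of each given length, so it preserves the measure. On $\Omega=\Omega_0$, with its measure $\mu$, define $\cR$ by
$$(\omega,\omega')\in\cR\quad\Longleftrightarrow\quad(\omega'_j)_{j\geq k}\in\Gamma_k\,(\omega_j)_{j\geq k}\ \text{ for some }k.$$
The condition for $k$ implies the condition for $k+1$, so $\cR$ is a p.m.p.\ equivalence relation. It contains the tail relation, so it is ergodic. Let
$$M=L(\cR)$$
be its von Neumann algebra \cite{FM77}. It is a type $\II_1$ factor with separable predual and with Cartan subalgebra $\rL^\infty(\Omega)$. By construction, $\cR$ is the product of an equivalence relation with the tail relation on $\{0,1\}^\N$. Hence $M\cong M\ovt R$.

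\begin{prop}\label{prop exchange}
Let $u_1,\dots,u_N$ be a symmetric family of unitaries in $M$ and let $\eta>0$. Then there exist a symmetric family $v_1,\dots,v_N$ of contractions in $M$ with $\|v_i-u_i\|_2\leq\eta$, an integer $\ell\geq1$, and contractions $y_\kappa,w_{b,\kappa}\in M$, indexed by $1\leq\kappa\leq2^{16\ell}$ and $b\in\{1,\dots,N\}^\ell$, such that
$$\E_{a,b}\Big\|v_av_b-\sum_\kappa w_{b,\kappa}\,v_a\,y_\kappa\Big\|_2^2\leq4^{-\ell}.$$
\end{prop}

\begin{proof}
For $p,q\in W_0\times\dots\times W_{k-1}$ and $g\in\Gamma_k$, let $\iota_k(e_{p,q}\otimes g)\in M$ be the partial isometry associated with the partial transformation $(q,\omega)\mapsto(p,g\omega)$, $\omega\in\Omega_k$. This defines unital $*$-homomorphisms $\iota_k:\cA_k\to M$ such that $\iota_{k+1}\circ\pi_k=\iota_k$ and $\|\iota_k(x)\|\leq\|x\|_{\max}$.

The union of their images contains the indicator functions of all cylinders, as well as partial isometries whose graphs cover $\cR$. It is therefore weakly dense in $M$. Let $A$ be the $C^*$-inductive limit of the maximal completions of the $\cA_k$. By Kaplansky's density theorem, the image of the open unit ball of $A$ is $\|\cdot\|_2$-dense in the unit ball of $M$. An element of $\cA_k$ whose norm in $A$ is less than $1$ has maximal norm less than $1$ at some later level. Hence there is a symmetric test whose image $v_1,\dots,v_N$ in $M$ satisfies $\|v_i-u_i\|_2\leq\eta$.

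This test is treated at some step $k$. We apply $\iota_{k+1}$ to the elements provided by Theorem \ref{thm exchange} at that step. It remains to check that $\iota_{k+1}$ preserves the $2$-norm of each error term $x$. If $g\in\Gamma_{k+1}$ and $0<|g|\leq K_{k+1}$, then $g$ has no fixed point in $W_{k+1}$, by the girth condition. So $g$ has no fixed point in $\Omega_{k+1}$, and $\tau(\iota_{k+1}(e_{p,q}\otimes g))=0$. By the choice of $K_{k+1}$, it follows that $\tau\circ\iota_{k+1}$ agrees with the canonical trace of $\cA_{k+1}$ on $x^*x$.
\end{proof}

\begin{prop}\label{prop nonamenable}
The Schreier graph of every orbit of $\Gamma_0\curvearrowright\Omega$ is $(1+\varepsilon)$-sparse. Consequently, $\cR$ and $M$ are not amenable.
\end{prop}

\begin{proof}
Put $W_{<k}=W_0\times\dots\times W_{k-1}$. For $g\in\Gamma_0$ and $p\in W_{<k}$, let $g|_p\in\Gamma_k$ be the iterated section. Let $\cG_k$ be the Schreier graph of the action of $\Gamma_0$ on $W_{<k}\times\Gamma_k$ given by $g(p,h)=(gp,g|_p\,h)$. We show by induction that $\cG_k$ is $\theta_k$-sparse, where
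$$\theta_k=\prod_{j<k}(1+5/K_j).$$
Note that $\theta_k\leq1+\varepsilon$ by \eqref{eq summable}. The graph $\cG_0$ is a tree, so it is $1$-sparse.

Write $\Gamma_k=\prod_\beta\F(S_\beta)$ and let $(X_\beta)_\beta$ be the colored action chosen at step $k$. The graph $\cG_{k+1}$ consists of two disjoint copies of the Schreier graph of the action
$$g(p,z)=(gp,g|_p\,z),\qquad(p,z)\in W_{<k}\times\prod_\beta\widetilde X_\beta.$$
Let $Z$ be a finite subgraph of the latter. For an edge $[s,(p,z)]$ of $Z$, the section $s|_p$ is a generator, so it belongs to some $S_\beta$. We assign to this edge of $Z$ the edge $[s|_p,z_\beta]$ of $\widetilde X_\beta$. Counting preimages defines a weight on each $E(\widetilde X_\beta)$. Let $T_\beta\subset\widetilde X_\beta$ be a forest given by Lemma \ref{lem cover}. We may take its vertex set to be the projection of $V(Z)$ to $\widetilde X_\beta$. Let $Z'\subset Z$ consist of all the vertices of $Z$ and of those edges which are assigned to an edge of some $T_\beta$. Then
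$$|E(Z)|\leq(1+5/K_k)\,|E(Z')|.$$

Each component of $T_\beta$ is a subtree of a Schreier graph, so it embeds in the Cayley tree of $\F(S_\beta)$, with its labels and orientations. Right translations make the images of the components disjoint. We get injections $\phi_\beta:V(T_\beta)\to\F(S_\beta)$ such that $\phi_\beta(s'z')=s'\phi_\beta(z')$ for every edge $[s',z']$ of $T_\beta$. Then $(p,z)\mapsto(p,(\phi_\beta(z_\beta))_\beta)$ embeds $Z'$ in $\cG_k$. So $|E(Z')|\leq\theta_k|V(Z)|$, which completes the induction.

Now let $\omega\in\Omega$, and write $\omega_{<k}\in W_{<k}$ for its first $k$ coordinates. Suppose that $g\omega=\omega$ and $K_k\geq|g|$. Then $g|_{\omega_{<k}}$ has length at most $K_k$ and fixes $\omega_k$, so it is trivial. Thus $g$ fixes the vertex $(\omega_{<k},1)$ of $\cG_k$.

Let $Z$ be a finite subgraph of the orbit of $\omega$, and choose $g_z\in\Gamma_0$ with $g_z\omega=z$ for each $z\in V(Z)$. Apply the preceding observation to the elements $g_{sz}^{-1}sg_z$, where $[s,z]\in E(Z)$. It shows that for large $k$, the map $z\mapsto g_z(\omega_{<k},1)$ is a morphism of labelled graphs from $Z$ to $\cG_k$. It is injective for large $k$, since its first coordinate is $z_{<k}$. Hence $|E(Z)|\leq(1+\varepsilon)|V(Z)|$.

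Finally, suppose that $\cR$ is hyperfinite, and let $s_1,s_2$ be the generators of $\Gamma_0$. Since $\varepsilon<1$, there is a subrelation $\mathcal T\subset\cR$ with finite classes such that
$$\sum_{i=1,2}\mu\big(\{\omega\mid(\omega,s_i\omega)\in\mathcal T\}\big)>1+\varepsilon.$$
By invariance of $\mu$, the left side is the integral of $|E(Z_\omega)|/|V(Z_\omega)|$, where $Z_\omega$ is the subgraph induced on the $\mathcal T$-class of $\omega$. This is a contradiction. By \cite{CFW81}, neither $\cR$ nor $M$ is amenable.
\end{proof}

\section{Full subfactors}\label{section full}

We use fullness through the following consequence of Connes' spectral gap theorem.

\begin{lem}\label{lem gap}
Let $P$ be a full type $\II_1$ factor and let $\gamma\in\,]0,1[$. There is a symmetric family of unitaries $u_1,\dots,u_N\in P$ such that, for all $\ell\geq1$,
$$\E_{a,a'}\big\|\E_b\,u_b^*\,u_a^*u_{a'}\,u_b\big\|_2\leq2\gamma^\ell,$$
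where $a,a',b$ range over $\{1,\dots,N\}^\ell$.
\end{lem}

\begin{proof}
To a finite family of unitaries, associate the operator $\Phi=\frac1N\sum_i\lambda(u_i^*)\rho(u_i)$ on $\rL^2(P)$. Let $e$ be the projection onto $\C1$. By \cite[Theorem 2.1]{Co76}, there are finitely many unitaries $u_i$ and a constant $C$ such that
$$\|x-\tau(x)\|_2^2\leq C\sum_i\|u_ix-xu_i\|_2^2\qquad\text{for all }x\in P.$$
After adding their adjoints and sufficiently many copies of $1$, we have $\Phi\geq0$ and $\|\Phi-e\|<1$. Replacing the family by all its products of a fixed length replaces $\Phi$ by a power. Appending the adjoints then leaves $\Phi$ unchanged. We thus obtain a symmetric family with $\|\Phi-e\|\leq\gamma$. For every unitary $c\in P$,
$$\|\E_b\,u_b^*cu_b\|_2=\|\Phi^\ell(c)\|_2\leq|\tau(c)|+\gamma^\ell.$$

Since $P$ is a factor, the minimality of the spatial tensor norm shows that $\varphi(\lambda(x)\rho(y))=\tau(x)\tau(y)$ defines a tracial state on $C^*_{\lambda\cdot\rho}(P)$. This algebra contains the compact operators (\cite[Theorem 2.1]{Co76}, see also \cite[Theorem A]{Ma18}), and a tracial state must vanish on them. Therefore $\varphi(e)=0$. By the symmetry of the family,
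$$\E_{a,a'}|\tau(u_a^*u_{a'})|^2=\varphi(\Phi^{2\ell})=\varphi\big((\Phi-e)^{2\ell}\big)\leq\gamma^{2\ell}.$$
The lemma follows from the last two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main factor}]
Let $M=L(\cR)$. We have seen that $M$ is a nonamenable type $\II_1$ factor with separable predual, that it has a Cartan subalgebra and that $M\cong M\ovt R$. Suppose that $P\subset M$ is a full type $\II_1$ subfactor. Take $u_1,\dots,u_N\in P$ as in Lemma \ref{lem gap} with $\gamma=2^{-38}$. Then take $v_i$, $\ell$, $y_\kappa$ and $w_{b,\kappa}$ as in Proposition \ref{prop exchange} with $\eta=1/10$. We estimate in two ways the element
$$\xi=\E_{a,b}\,v_av_b\,u_b^*u_a^*.$$

The operator $\Theta=\frac1N\sum_i\lambda(v_i)\rho(u_i^*)$ on $\rL^2(M)$ is self-adjoint, because both families are symmetric. We have $\xi=\Theta^{2\ell}1$ and $\langle\Theta1,1\rangle\geq9/10$. By Jensen's inequality,
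\begin{equation}\label{eq lower}
\|\xi\|_2\geq\langle\Theta^{2\ell}1,1\rangle\geq(0.81)^\ell.
\end{equation}

For the upper bound, put $\xi_{b,\kappa}=\E_a\,v_a\,y_\kappa\,u_b^*u_a^*$. Since $w_{b,\kappa}$ does not depend on $a$, Proposition \ref{prop exchange} gives
$$\Big\|\xi-\sum_\kappa\E_b\,w_{b,\kappa}\,\xi_{b,\kappa}\Big\|_2\leq2^{-\ell}.$$
Since $v_ay_\kappa$ is a contraction which does not depend on $b$, Lemma \ref{lem gap} gives
\begin{align*}
\E_b\|\xi_{b,\kappa}\|_2^2&=\E_{a,a'}\,\tau\Big(v_ay_\kappa\,\big(\E_b\,u_b^*u_a^*u_{a'}u_b\big)\,y_\kappa^*v_{a'}^*\Big)\\
&\leq\E_{a,a'}\big\|\E_b\,u_b^*u_a^*u_{a'}u_b\big\|_2\leq2\gamma^\ell.
\end{align*}
There are $2^{16\ell}$ indices $\kappa$, and the $w_{b,\kappa}$ are contractions. Hence
$$\|\xi\|_2\leq2^{-\ell}+2^{16\ell}\sqrt2\,\gamma^{\ell/2}=2^{-\ell}+\sqrt2\cdot8^{-\ell}\leq(0.7)^\ell.$$
This contradicts \eqref{eq lower}. So $M$ has no full type $\II_1$ subfactor, and in particular it does not contain $L(\F_2)$.
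\end{proof}

\begin{proof}[Proof of Corollary \ref{cor types}]
By tensoring $Q$ with the Araki--Woods factor $R_\infty$, we may assume that $Q$ is of type $\III_1$. Its continuous core is then an amenable type $\II_\infty$ factor, hence isomorphic to $R\ovt\B(\ell^2)$ by \cite{Co76}. So the continuous core of $M\ovt Q$ is isomorphic to $M\ovt\B(\ell^2)$, and each of its nonzero finite corners is isomorphic to $M$.

Let $P\subset M\ovt Q$ be a type $\II_1$ subfactor with a faithful normal conditional expectation $E_P$. The modular group of $\varphi=\tau\circ E_P$ fixes $P$ pointwise. Therefore $P$ commutes with $L(\R)$ in the core $(M\ovt Q)\rtimes_{\sigma^\varphi}\R$. The canonical trace is semifinite on $L(\R)$, so there is a nonzero projection $p\in L(\R)$ of finite trace. Then $x\mapsto xp$ embeds $P$ in a finite corner of the core. By Theorem \ref{main factor}, $P$ is not full.

For the last assertion, take $Q$ amenable of type $\III_\lambda$. Then $M\ovt Q$ is of type $\III_\lambda$, and it is nonamenable because it has a conditional expectation onto $M$.
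\end{proof}

\begin{proof}[Proof of Theorem \ref{main relation}]
Item $(\rm i)$ is Proposition \ref{prop nonamenable}. An essentially free action of $\F_2$ on $Y$ with orbits in $\cR|_Y$ gives a unitary representation of $\F_2$ in $1_YM1_Y$ in which every nontrivial element has trace zero. It generates a copy of $L(\F_2)$ in $1_YM1_Y\cong M$, which is impossible by Theorem \ref{main factor}. This proves $(\rm ii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor cost}]
An ergodic subrelation $\mathcal S\subset\cR$ has infinite classes, so its cost is at least $1$. Suppose that it is larger than $1$. By Gaboriau's induction formula \cite{Ga00}, the restriction of $\mathcal S$ to a set $Y$ of small positive measure has normalized cost larger than $2$. An ergodic p.m.p.\ relation of cost larger than $2$ contains the orbits of an essentially free action of $\F_2$. This follows from results of Kechris--Miller \cite{KM04}, Pichot and Hjorth \cite{Hj06}, as explained in \cite{GL09}. It contradicts Theorem \ref{main relation}.$(\rm ii)$, so $\mathcal S$ has cost $1$. Finally, a treeable relation with infinite classes and cost $1$ is hyperfinite \cite{Ga00}.
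\end{proof}

\end{document}
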